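\documentclass[11pt, reqno]{amsart}
\usepackage{amsthm, amsmath, amsfonts, amssymb}

\newtheorem{prop}{Proposition}
\newtheorem{lem}{Lemma}
\def\R{{\mathbb R}}
\def\C{{\mathbb C}}
\def\E{{\mathbb E}}
\def\P{{\mathbb P}}
\def\NN{{\mathcal N}}
\DeclareMathOperator{\conv}{conv}
\DeclareMathOperator{\re}{Re}

\begin{document}

\title[The number of vertices of a random polygon]
{The number of vertices of a random polygon\\ and the second Painlev\'e equation}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $N_n$ be the number of vertices of the convex hull of $n$ independent uniform points in a smooth, positively curved planar convex body of unit area and affine perimeter $\Omega$. We prove that
$$\E z^{N_n} \sim \exp\bigl(p(z)\,\Omega\, n^{1/3}\bigr), \qquad z>0,$$
where $p(z)$ is the largest real pole of a distinguished solution of the second Painlev\'e equation with parameter $(\sqrt{1+8z}-1)/2$. We also find an asymptotic equivalent of $\P\{N_n=k\}$ for all $k$ of order $n^{1/3}$. This gives the large deviation principle and the local limit theorem for $N_n$. For Poisson samples, we find every cumulant up to $o(1)$.
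\end{abstract}
\maketitle

\section{Introduction}
Let $K\subset\R^2$ be a convex body of area one whose boundary is of class $C^4$ and has positive curvature $\kappa$. Its {\it affine perimeter} $\Omega$ is the integral of $\kappa^{1/3}$ along the boundary. Let $N_n$ be the number of vertices of the convex hull of $n$ independent uniform points of $K$, and let $\NN_\lambda$ be the same number for a Poisson process of intensity $\lambda$ in $K$. In 1963 R\'enyi and Sulanke \cite{RS} showed that
$$\E N_n\sim (2/3)^{1/3}\,\Gamma(5/3)\,L, \qquad L:=\Omega n^{1/3}.$$
The problem treated here is to find the probabilities $\P\{N_n=k\}$ for all $k$ of this natural order, whether or not $k$ is close to the mean.

Typical fluctuations are well understood. The central limit theorem is due to Groeneboom \cite{Gro} for the disc, and to Reitzner \cite{Rei} and Pardon \cite{Par} for more general bodies. See \cite{FH, CY} for the variance and \cite{LSY} for the rate of normal approximation. Much less is known about deviations of the order of the mean. Vu \cite{Vu} and Calka and Schreiber \cite{CS} gave exponential upper bounds, with a power of $n$ smaller than $n^{1/3}$ in the exponent. For the ball, Grote and Th\"ale \cite{GrT} bounded the cumulants and obtained moderate deviations in a restricted range. Marckert \cite{Mar} found a recursion for $\P\{N_n=k\}$ in the disc and evaluated it for small $n$. Finer results exist for random convex chains in a triangle, which typically have only about $\log n$ vertices; see \cite{Buc, GuT, BT, MM}. For smooth bodies, including the disc, we know of no earlier proof that a large deviation rate function exists.

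To state the answer, take $z>0$, define $\ell>0$ by $\ell(\ell+1)=2z$, and consider
\begin{equation}\label{PII}
q''(s)=2q^3-4sq+4\ell .
\end{equation}
The substitution $q(s)=4^{1/3}y(-4^{1/3}s)$ turns this into the second Painlev\'e equation $y''=2y^3+xy+\ell$. All solutions of the latter are meromorphic in $\C$, for every complex $\ell$; see \cite{GLS}. We will see that \eqref{PII} has exactly one real solution with $q(s)=O(1/s)$ as $s\to+\infty$, and that this solution has a largest real pole. Denote this pole by $p(z)$ and put $\Lambda(t):=p(e^t)$. The function $\Lambda$ turns out to be real analytic, with $\Lambda''>0$ and $\Lambda'(\R)=(0,\infty)$. For $x>0$, define $t_x$ by $\Lambda'(t_x)=x$ and put $I(x):=xt_x-\Lambda(t_x)$.

We prove three formulas. First, as $n\to\infty$,
\begin{equation}\label{main1}
\E z^{N_n}=(1+o(1))\,e^{p(z)L}, \qquad z>0.
\end{equation}
Second, uniformly over the integers $k$ such that $x=k/L$ lies in a fixed compact subset of $(0,\infty)$,
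\begin{equation}\label{main2}
\P\{N_n=k\}=\frac{1+o(1)}{\sqrt{2\pi L\,\Lambda''(t_x)}}\;e^{-L\,I(x)} .
\end{equation}
Both formulas also hold for $\NN_n$. Third, for each $j\ge1$ the $j$th cumulant of $\NN_\lambda$ equals
\begin{equation}\label{main3}
\Lambda^{(j)}(0)\,\Omega\lambda^{1/3}+o(1), \qquad \lambda\to\infty .
\end{equation}

By \eqref{main1} and the G\"artner--Ellis theorem, $N_n/L$ satisfies the large deviation principle with speed $L$, and the rate function is the Legendre transform of $\Lambda$. Near the mean, \eqref{main2} is the local limit theorem. For integer $\ell$, our $q$ is the classical rational solution of \eqref{PII}, so $p(z)$ is algebraic. For instance, $\ell=2$ gives $q=3s^2/(s^3-1)-1/s$, whence
$$\E\, 3^{N_n}\sim e^{\Omega n^{1/3}} .$$

The method comes from Vysotsky's computation \cite{Vys} of the probability that an integrated exponential random walk stays above a parabola. There the parabola is deformed until it touches the random convex path. The constraints on the two sides of the contact point then separate (the ``chaining property''), which leads to a quadratic recursion and to a solvable differential equation. We apply this scheme to the boundary of the convex hull. For circular arcs, such a decomposition of the hull already appears in Marckert \cite{Mar}, who builds on work of Buchta; Proposition~\ref{CHAIN} is a version of it for arbitrary convex graphs. The new steps are the solution of the resulting equation and the proof of its stability under a change of the curve.

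In Sec.~\ref{Sec Chain} we derive the chaining equation. In Sec.~\ref{Sec DE} we solve it for the parabola, and \eqref{PII} appears. In Sec.~\ref{Sec Comp} we compare short smooth arcs with the parabola and deduce \eqref{main1}--\eqref{main3}.

\section{``Pinned arcs'' and the chaining equation}\label{Sec Chain}
We start with a geometric remark. Let $A_1,\dots,A_m$, $m\ge3$, be extreme points of a convex body $Q$, listed in cyclic order, and let $S_i$ be the part of $Q$ cut off by the chord $A_iA_{i+1}$. For a finite set $\Pi\subset Q$, attach to the polygon $A_1\dots A_m$ the polygons $\conv((\Pi\cap S_i)\cup\{A_i,A_{i+1}\})$. The union lies in $Q$, so its angles at the points $A_i$ are less than $\pi$. Its other angles are angles of convex polygons. Hence the union is convex and equals $\conv(\Pi\cup\{A_1,\dots,A_m\})$. The vertices of this hull can therefore be counted in each $S_i$ separately. We call this the {\it gluing rule}.

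Let $f$ be a function with continuous $f''>0$ on a compact interval. We parametrize its graph by the affine length $\sigma$, so that $d\sigma=f''(x)^{1/3}dx$, and write $x=x(\sigma)$. For $a<b$, let $A$ and $B$ be the corresponding points of the graph, and let $S(a,b)$ be the region between the arc and the chord $AB$. Let $h(x)$ be the height of the chord above the graph, and put
$$r(\sigma)=r_{a,b}(\sigma):=h(x(\sigma))\,x'(\sigma), \qquad a<\sigma<b .$$
Take a Poisson process of intensity $\lambda$ in $S(a,b)$ and add the two ``pins'' $A$ and $B$. Let $\nu_\lambda(a,b)$ be the number of Poisson points that are vertices of the convex hull of this set, and put
$$W_\lambda(a,b):=\E z^{\nu_\lambda(a,b)+1}, \qquad z\in\C .$$

\begin{lem}\label{BOUND}
For $z>0$ we have $\E z^{\NN_\lambda}\le e^{C(z\lambda)^{1/3}}$ and $\E z^{N_n}\le e^{C(zn)^{1/3}}$. The function $W_\lambda(a,b)$ extends to an entire function of $(\lambda,z)$, and $|W_\lambda(a,b)|\le|z|e^{C|z\lambda|^{1/3}}$ for $\re\lambda\ge0$. Here $C$ depends only on the size of a square containing $K$ or $S(a,b)$.
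\end{lem}

\begin{prop}[{\bf Chaining equation}]\label{CHAIN}
We have $W_0(a,b)=z$ and
\begin{equation}\label{chain}
\partial_\lambda W_\lambda(a,b)=\int_a^b r_{a,b}(\sigma)\bigl(W_\lambda(a,\sigma)W_\lambda(\sigma,b)-W_\lambda(a,b)\bigr)\,d\sigma .
\end{equation}
\end{prop}

\begin{proof}[{\bf Proof of Proposition~\ref{CHAIN}}]
A shear and a vertical dilation carry our process to a process of unit intensity in
$$S^\lambda(a,b):=\{(x,y): x(a)\le x\le x(b),\ -\lambda h(x)\le y\le0\}.$$
Write its points as $(x(\sigma),-\mu h(x(\sigma)))$. In the coordinates $(\sigma,\mu)\in(a,b)\times(0,\lambda)$ the intensity is $r(\sigma)\,d\sigma d\mu$. Put $V:=\int_a^b r$. With probability $e^{-\lambda V}$ there are no points. Otherwise, the point $X$ with the largest $\mu$ has density $r(\sigma)e^{-(\lambda-\mu)V}$. Given $X$, the other points form a process of unit intensity in $S^\mu(a,b)$.

The two pins and $X$ are extreme points of $S^\mu(a,b)$. Since $-\mu h$ differs from $\mu f$ by a linear function, the parts cut off by the chords joining $X$ to the pins are sheared copies of $S^\mu(a,\sigma)$ and $S^\mu(\sigma,b)$. By the gluing rule,
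$$W_\lambda(a,b)=ze^{-\lambda V}+\int_0^\lambda e^{-(\lambda-\mu)V}\int_a^b r(\sigma)W_\mu(a,\sigma)W_\mu(\sigma,b)\,d\sigma\,d\mu .$$
Differentiation gives \eqref{chain}.
\end{proof}

\begin{proof}[{\bf Proof of Lemma~\ref{BOUND}}]
By Valtr's theorem \cite{Val}, $k\ge1$ uniform points of a square are in convex position with probability $\binom{2k-2}{k-1}^2/k!^2\le16^k/k!^2$. Hence, inside a square of area $\alpha$, the expected number of $k$-subsets in convex position is at most $(16\alpha\lambda)^k/k!^3$. This also holds for $n$ uniform points of $K$, with $\lambda=n$. The vertex set is one of these subsets, and $\sum_k y^{3k}/k!^3\le e^{3y}$ for $y\ge0$. This proves the first two bounds.

By the Mecke formula,
$$W_\lambda(a,b)=z\sum_{k\ge0}\frac{(z\lambda)^k}{k!}\int e^{-\lambda\,|S(a,b)\setminus\conv(A,B,X_1,\dots,X_k)|}\,dX_1\dots dX_k ,$$
where the integral is over the $k$-tuples in $S(a,b)$ that are in convex position together with $A$ and $B$. The remaining claims follow from the same estimate.
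\end{proof}

\section{The differential equation for the parabola}\label{Sec DE}
In this section $f(x)=x^2/2$. Then $\sigma=x$, and $r_{a,b}$ equals
$$r_0(\sigma):=(\sigma-a)(b-\sigma)/2 .$$
By affine invariance, $W_\lambda(a,b)=w(\lambda^{1/3}(b-a),z)$, where $w(\tau,z):=W_{\tau^3}(0,1)$. By Lemma~\ref{BOUND}, the function $w$ is entire and
\begin{equation}\label{sector}
|w(\tau,z)|\le |z|e^{C|z|^{1/3}|\tau|}, \qquad |\arg\tau|\le\pi/6 .
\end{equation}
For large $\re s$ we define
\begin{equation}\label{laplace}
u(s)=u(s,z):=2\int_0^\infty e^{-s\tau}\,\tau\,w(\tau,z)\,d\tau .
\end{equation}
The asymptotics of $w$ rests on three lemmata, whose proofs are postponed to the end of the section.

\begin{lem}\label{LOWER}
If $0<z\le1$ and $\tau\ge d\ge4$, then $w(\tau,z)\ge z^{\tau/d}e^{-4d^2\tau}$. If $z\ge1$ and $\tau$ is a positive integer, then $w(\tau,z)\ge(\E z^{\nu_1(0,1)})^\tau$.
\end{lem}

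\begin{lem}\label{ODE}
Let $z\in\C\setminus\{0\}$ and $\ell(\ell+1)=2z$. Then $u$ extends to a meromorphic function in $\C$ and satisfies
\begin{equation}\label{kdv}
u'''=6uu'-4su'-8u .
\end{equation}
We have $u=q^2-q'$, where $q$ solves \eqref{PII} and $q(s)\sim\ell/s$ as $s\to+\infty$. At each pole $s_0$ of $u$,
\begin{equation}\label{laurent}
u(s)=\frac{2}{(s-s_0)^2}+\frac{2s_0}{3}+O(s-s_0).
\end{equation}
In each half-plane $\re s\ge \mathrm{const}$, the function $u$ is holomorphic and $O(|s|^{-2})$ for large $|s|$, locally uniformly in $z$.
\end{lem}

\begin{lem}\label{POLES}
For $z>0$ and $\ell>0$, this $q$ is the only real solution of \eqref{PII} that is $O(1/s)$ at $+\infty$. It has a largest real pole $p(z)$, which is also a pole of $u$. For complex $z\ne0$, the function $u(\cdot,z)$ has no poles in $\re s\ge p(|z|)$, except for the pole $p(z)$ when $z>0$.
\end{lem}

\begin{prop}\label{PARABOLA}
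Each $z_0\in\C\setminus\{0\}$ has a neighbourhood in which, for some $\varepsilon>0$ and uniformly in $\tau\ge1$, the following holds.
\begin{itemize}
\item[(i)] If $z_0>0$, then $p$ extends holomorphically to this neighbourhood and $w(\tau,z)=e^{p(z)\tau}(1+O(e^{-\varepsilon\tau}))$.
\item[(ii)] If $z_0\notin(0,\infty)$, then $w(\tau,z)=O(e^{(p(|z|)-\varepsilon)\tau})$.
\end{itemize}
Moreover, $\Lambda''>0$ on $\R$ and $\Lambda'(\R)=(0,\infty)$.
\end{prop}

\begin{proof}[{\bf Proof of Proposition~\ref{PARABOLA}}]
Let $z_0>0$ and $p_0:=p(z_0)$. By Lemmata~\ref{ODE} and~\ref{POLES}, there is an $\varepsilon>0$ such that $p_0$ is the only pole of $u(\cdot,z_0)$ in $\re s\ge p_0-4\varepsilon$. Remove the disc $|s-p_0|<\varepsilon$ from this half-plane.

At a large real $s$, the values of $u,u',u''$ are holomorphic in $z$, and solutions of \eqref{kdv} depend holomorphically on their initial data. Hence for $z$ near $z_0$ the function $u$ is holomorphic in $(s,z)$ on any given compact part of the remaining set. Large $|s|$ are covered by Lemma~\ref{ODE}.

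By \eqref{laurent}, the integrals $\frac1{4\pi i}\oint su\,ds$ and $\frac1{8\pi i}\oint s^2u\,ds$ around the disc give the number and the sum of the poles inside it. So for $z$ near $z_0$ there is exactly one such pole, and it is holomorphic in $z$. For real $z$ it is the rightmost pole, hence equals $p(z)$. We keep this notation for complex $z$. Now invert \eqref{laplace} and move the contour to the line $\re s=p_0-4\varepsilon$. This gives
$$2\tau w(\tau,z)=2\tau e^{p(z)\tau}+O(e^{(p_0-4\varepsilon)\tau}),$$
which proves (i). The same argument with $p_0:=p(|z_0|)$ and no disc removed proves (ii), because $p$ is continuous by (i).

The function $\Lambda(t)=\lim\tau^{-1}\log w(\tau,e^t)$ is convex and nondecreasing. Comparing the constant term in \eqref{laurent} with \eqref{laplace} and (i), we get
$$\frac{\Lambda(t)}3=\int_0^\infty\tau\bigl(w(\tau,e^t)e^{-\Lambda(t)\tau}-1\bigr)\,d\tau .$$
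The integral converges uniformly in a complex neighbourhood of any real $t$, so we may differentiate it twice. If $\Lambda''(t)=0$, then with $\nu=\nu_1(0,\tau)$ we obtain
$$0=\int_0^\infty\tau\,\E\Bigl[(\nu+1-\Lambda'(t)\tau)^2\,e^{t(\nu+1)-\Lambda(t)\tau}\Bigr]d\tau ,$$
which is impossible. Thus $\Lambda''>0$.

By Lemma~\ref{LOWER}, $\Lambda(t)\ge t/d-4d^2$ for all $t<0$ and $d\ge4$, so $\Lambda'(-\infty)=0$. Also $\Lambda(t)\ge\log\E e^{t\nu_1(0,1)}$ for $t>0$. Since $\nu_1(0,1)$ is unbounded, $\Lambda'(+\infty)=\infty$.
\end{proof}

\begin{proof}[{\bf Proof of Lemma~\ref{LOWER}}]
We use the process of unit intensity in $S(0,\tau)$. Put $k:=\lfloor\tau/d\rfloor$ and $d':=\tau/k\in[d,2d]$. The boxes
$$\{|x-jd'|\le1/2,\ 0\le y-x^2/2\le1\}, \qquad 1\le j<k,$$
are disjoint, have unit area, and lie in $S(0,\tau)$. With probability at least $e^{-4d^2\tau}$, each box contains one point and there are no other points with $y-x^2/2\le d'^2$. On this event, the broken line through the pins and these $k-1$ points stays within height $1+(d'+1)^2/8<d'^2$ of the parabola. All other points lie between this line and the chord, so $\nu_1(0,\tau)+1\le k$. This gives the first bound.

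For the second bound, add pins at the integer points of the arc. This cannot create new Poisson vertices. By the gluing rule, $\nu_1(0,\tau)$ is therefore at least a sum of $\tau$ independent copies of $\nu_1(0,1)$.
\end{proof}

\begin{proof}[{\bf Proof of Lemma~\ref{ODE}}]
Put $M(\tau):=\tau w(\tau,z)$. At $\lambda=1$, equation \eqref{chain} reads $\frac\tau3w'+\frac{\tau^3}{12}w=\frac12M*M$, where $*$ is the convolution on $[0,\infty)$. Multiplying by $12\tau$, we get
$$4(\tau M'-M)+\tau^3M=6\tau\,(M*M).$$
For the Laplace transform $F=u/2$ of $M$, this becomes $-4(sF)'-4F-F'''=-6(F^2)'$, which is \eqref{kdv}.

Equation \eqref{kdv} is the similarity reduction of the Korteweg--de Vries equation. Its relation to \eqref{PII} is classical (see \cite{FA}); we repeat the computation to identify the parameter. The function $v:=u-2s$ satisfies $v'''=6vv'+8sv'+4v$. Therefore
$$J:=vv''-\tfrac12v'^2-2v^2u$$
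is constant. Since $w(0,z)=z$, we have $u=2zs^{-2}+O(s^{-3})$, $u'=O(s^{-3})$, and $u''=O(s^{-4})$ as $s\to+\infty$. Hence $J=-2-16z=-2(2\ell+1)^2$. For large $s$ put
$$q:=-\frac{v'+4\ell+2}{2v}.$$
Then $q\sim\ell/s$ and
$$q^2-q'=\frac{(4\ell+2)^2-v'^2+2vv''}{4v^2}=u .$$
Consequently,
$$q''=2qq'-v'-2=2q(q^2-u)+2qv+4\ell=2q^3-4sq+4\ell .$$
So $q$, and with it $u$, is meromorphic in $\C$.

Substituting a Laurent series into \eqref{PII}, we find that at a pole
$$q=\pm\Bigl(\frac1{s-s_0}+\frac{2s_0}3(s-s_0)\Bigr)+O\bigl((s-s_0)^2\bigr).$$
For the upper sign $q^2-q'$ has the form \eqref{laurent}, and for the lower sign it is regular.

Finally, by \eqref{sector} we may rotate the ray of integration in \eqref{laplace} to $\arg\tau=\pm\pi/6$. If $\re s$ is bounded below and $|s|$ is large, then $\re(se^{\pm i\pi/6})\ge|s|/4$ for one of the signs. The last claim follows.
\end{proof}

\begin{proof}[{\bf Proof of Lemma~\ref{POLES}}]
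Let $y\not\equiv0$ be the difference of two real solutions that are $O(1/s)$. Then $y''=-(4s+O(s^{-2}))y$. The function $e:=y^2+y'^2/(4s)$ satisfies $e'\ge-(s^{-1}+O(s^{-5/2}))e$, so $e\ge c/s$ for large $s$, with $c>0$. By Sturm's theorem $y$ oscillates, so $y'$ has arbitrarily large zeros. At these zeros $y^2\ge c/s$, contradicting $y=O(1/s)$. This proves uniqueness.

For $z>0$, let $p$ be the abscissa of convergence of \eqref{laplace}. It is finite by \eqref{sector} and Lemma~\ref{LOWER}, since $w$ increases with $z$. The integrand is positive, so by Landau's theorem $p$ is a singular point of $u$. Thus $p$ is a pole of $u$, and hence of $q$.

Suppose $q$ has a zero or a pole in $(p,\infty)$, and let $s_1$ be the largest one. Then $q>0$ on $(s_1,\infty)$. Since $q'=q^2-u\ge-u$, the function $q$ stays bounded as $s\downarrow s_1$, so $s_1$ is not a pole. If it is a zero, then $q'(s_1)=-u(s_1)<0$, which is also impossible. Hence $p$ is the largest real pole of $q$.

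Now let $z\ne0$ be complex and $p=p(|z|)$. We have $|w(\tau,z)|\le w(\tau,|z|)$, so $u(\cdot,z)$ has no poles in $\re s>p$. Suppose $s_0=p+i\eta$ is a pole. For $x>0$,
$$u(p+x,|z|)-\re u(s_0+x,z)=2\int_0^\infty\tau e^{-(p+x)\tau}\Bigl(w(\tau,|z|)-\re\bigl[e^{-i\eta\tau}w(\tau,z)\bigr]\Bigr)d\tau .$$
By \eqref{laurent}, the left-hand side tends to $0$ as $x\downarrow0$. The integrand is nonnegative and does not decrease as $x\downarrow0$, so it vanishes identically. Thus $e^{-i\eta\tau}w(\tau,z)=w(\tau,|z|)$ for all $\tau\ge0$. Taking $\tau=0$ gives $z=|z|$, and then $\eta=0$.
\end{proof}

\section{Comparison with the parabola and the distribution of $N_n$}\label{Sec Comp}
We now assume that $f\in C^4$ and that $f''$, $1/f''$, $|f'''|$, $|f''''|$ are bounded by a constant $H$. We write $T:=b-a$. As before, the two lemmata are proved after the proposition.

\begin{lem}\label{RATES}
There is a constant $C_H$ such that for $T\le1/C_H$,
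$$r_0/2\le r\le2r_0, \qquad |r(\sigma)+r(a+b-\sigma)-2r_0(\sigma)|\le C_HT^2r_0(\sigma).$$
\end{lem}

\begin{lem}[{\bf Stability}]\label{STAB}
Let $z_0\ne0$. Put $\zeta:=z$ if $z_0>0$, and $\zeta:=|z|$ otherwise. There are a neighbourhood of $z_0$ and constants $\beta,T_0>0$, depending only on $z_0$ and $H$, such that for all $z$ in this neighbourhood, all $\lambda\ge0$, and all $T\le T_0$,
$$\bigl|W_\lambda(a,b)-w(\lambda^{1/3}T,z)\bigr|\le\beta T^2\,\bigl|w(\lambda^{1/3}T,\zeta)\bigr| .$$
\end{lem}

\begin{prop}\label{POISSON}
Put $L:=\Omega\lambda^{1/3}$ and let $\lambda\to\infty$. Uniformly in a neighbourhood of any $z_0>0$,
\begin{equation}\label{near}
\E z^{\NN_\lambda}=(1+o(1))\,e^{p(z)L}.
\end{equation}
Uniformly in a neighbourhood of any $z_0\in\C\setminus[0,\infty)$,
\begin{equation}\label{far}
\E z^{\NN_\lambda}=O\bigl(\lambda^{-1}e^{p(|z|)L}\bigr).
\end{equation}
Consequently, \eqref{main3} holds, and so does \eqref{main2} with $\NN_\lambda$ in place of $N_n$.
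\end{prop}

\begin{proof}[{\bf Proof of Proposition~\ref{POISSON}}]
We push the boundary of $K$ inwards in $m:=\lceil\log^2\lambda\rceil$ places until it touches the sample in each of them.

Place the origin inside $K$, and let $R(\theta)$ be the radial function of $K$. Fix a smooth $\varphi:\R\to[0,1]$ that is positive exactly on $(-1,1)$. For $1\le j\le m$, put $\varphi_j(\theta):=\varphi(m\theta-2\pi j)$ in the sector $|\theta-2\pi j/m|<1/m$, and $\varphi_j:=0$ elsewhere. These sectors are disjoint. Define the {\it depth} of a point of the $j$th sector with polar coordinates $(\varrho,\theta)$ as $(R(\theta)-\varrho)/\varphi_j(\theta)$. Let $A_j$ be the Poisson point of least depth in this sector, and let $\delta_j$ be its depth.

In each sector, the points of depth at most $\lambda^{-1/2}$ fill an area of at least $c\lambda^{-1/2}/m$. Hence, for large $\lambda$, the event
$$G:=\{\text{all $A_j$ exist and all } \delta_j\le\lambda^{-1/2}\}$$
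fails with probability at most $\exp(-\lambda^{2/5})$. By Lemma~\ref{BOUND} and the Cauchy--Schwarz inequality, the complement of $G$ contributes at most $\exp(C\lambda^{1/3}-\lambda^{2/5}/2)$ to $\E z^{\NN_\lambda}$. This is negligible in both \eqref{near} and \eqref{far}.

On $G$, consider the body $K'$ with radial function $R-\sum_j\delta_j\varphi_j$. This function is within $O(m^4\lambda^{-1/2})$ of $R$ in $C^4$. So $K'$ is convex with positive curvature, and its affine perimeter is $\Omega+O(m^4\lambda^{-1/2})$. The points $A_j$ divide $\partial K'$ into arcs whose affine lengths $T_j$ are of order $1/m$. After a rotation, each arc is the graph of a function $f$ as above, with $H$ depending only on $K$ and the choice of origin. With $\tau_j:=\lambda^{1/3}T_j$, we have $\sum_j\tau_j=L+o(1)$.

Given $A_1,\dots,A_m$, the other points form a Poisson process of intensity $\lambda$ in $K'$. By the gluing rule, the conditional expectation of $z^{\NN_\lambda}$ is the product of the functions $W_\lambda$ of the $m$ arcs. Now apply Lemma~\ref{STAB} and Proposition~\ref{PARABOLA}. Near $z_0>0$, the $j$th factor is $e^{p(z)\tau_j}(1+O(m^{-2}))$, which gives \eqref{near}. Near $z_0\notin[0,\infty)$, its modulus is at most $e^{-1}e^{p(|z|)\tau_j}$ for large $\lambda$, which gives \eqref{far}.

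By \eqref{near}, $\log\E e^{t\NN_\lambda}-L\Lambda(t)\to0$ uniformly in a complex disc around $t=0$. Cauchy's estimates give \eqref{main3}.

The local formula follows by the usual saddle point argument (cf.\ \cite{FMN}). With $x=k/L$ and $t=t_x$,
$$\P\{\NN_\lambda=k\}=\frac1{2\pi}\int_{-\pi}^{\pi}e^{-(t+i\theta)k}\,\E e^{(t+i\theta)\NN_\lambda}\,d\theta .$$
Here $t$ stays in a compact set, on which $\Lambda''$ is bounded away from zero. For a small fixed $\theta_0$ and $|\theta|\le\theta_0$, by \eqref{near} the integrand equals
$$(1+o(1))\,e^{-LI(x)}\exp\bigl(-L\Lambda''(t)\theta^2/2+O(L|\theta|^3)\bigr).$$
This range contributes the right-hand side of \eqref{main2}. By \eqref{far}, the other $\theta$ contribute $O(\lambda^{-1}e^{-LI(x)})$.
\end{proof}

\begin{proof}[{\bf Proof of Lemma~\ref{RATES}}]
The function $\psi(\sigma):=\log x'(\sigma)=-\frac13\log f''(x(\sigma))$ has two bounded derivatives. For $x=x(\sigma)$ we have
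$$h(x)=(x-x(a))\,(x(b)-x)\,f[x(a),x,x(b)].$$
The divided difference here is half the mean of $f''$ over uniformly distributed convex combinations of the three nodes. By Taylor's formula, up to factors $1+O(T^2)$, the three factors of $h(x)$ equal
$$(\sigma-a)e^{\psi(\frac{a+\sigma}2)}, \qquad (b-\sigma)e^{\psi(\frac{\sigma+b}2)}, \qquad \tfrac12e^{-3\psi(\frac{a+\sigma+b}3)} .$$
Multiply them by $x'(\sigma)=e^{\psi(\sigma)}$ and expand $\psi$ at the midpoint of $(a,b)$. We get
$$\frac{r(\sigma)}{r_0(\sigma)}=1+\psi'\Bigl(\frac{a+b}2\Bigr)\Bigl(\sigma-\frac{a+b}2\Bigr)+O(T^2).$$
The linear term changes sign under $\sigma\mapsto a+b-\sigma$, and both claims follow.
\end{proof}

\begin{proof}[{\bf Proof of Lemma~\ref{STAB}}]
Put
$$g:=w(\lambda^{1/3}T,\zeta), \quad X:=W_\lambda(a,b)/g, \quad Y:=w(\lambda^{1/3}T,z)/g, \quad D:=X-Y .$$
Subscripts $1$ and $2$ will mark the same quantities for the intervals $(a,\sigma)$ and $(\sigma,b)$, whose lengths are $T_1$ and $T_2$. Put $\rho:=g_1g_2/g$.

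By Proposition~\ref{PARABOLA}(i), the function $w(\tau,\zeta)e^{-p(\zeta)\tau}$ is continuous for $\tau\in[0,\infty]$ and $\zeta$ near $|z_0|$, and it is positive for real $\zeta$. In particular, $g\ne0$ in a small neighbourhood of $z_0$. The exponential factors cancel in $\rho$. Hence we can first choose $c\in(0,1)$ and then shrink the neighbourhood so that, for all $\lambda,a,b,\sigma$,
\begin{equation}\label{rho}
c\le\re\rho\le|\rho|\le1/c, \qquad |\rho|-\re\rho\le c/80 .
\end{equation}
Note also that $|Y|\le1$, and that $D=0$ at $\lambda=0$.

Below, all integrals are over $\sigma\in(a,b)$. Equation \eqref{chain} for our arc and for the parabola gives
$$\partial_\lambda X=\int r\rho\,(X_1X_2-X)+X\int(r-r_0)(\rho-1), \qquad \partial_\lambda Y=\int r_0\rho\,(Y_1Y_2-Y).$$
Subtracting, we obtain
\begin{equation}\label{D}
\partial_\lambda D+D\int r\rho=\int r\rho\,(X_1X_2-Y_1Y_2)+\int(r-r_0)\bigl[\rho(Y_1Y_2-Y)+X(\rho-1)\bigr].
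\end{equation}
The expression in square brackets is invariant under $\sigma\mapsto a+b-\sigma$. So, by Lemma~\ref{RATES}, the last integral is at most $C_1T^5$ in modulus whenever $|D|\le1$, where $C_1$ depends only on $c$ and $H$. Put $\beta:=480\,C_1/c$, and choose $T_0\le1/C_H$ with $\beta T_0^2\le1$.

Suppose that, for all intensities up to some value, $|D|\le\beta T^2$ on all intervals of length $T\le T_0$. For these intensities,
$$|X_1X_2-Y_1Y_2|\le\beta T_1^2+\beta T_2^2+\beta^2T_1^2T_2^2\le\beta(T^2-T_1T_2).$$
We have $\int r\le T^3/6$ and $\int rT_1T_2\ge T^5/120$. By \eqref{rho}, the modulus of the right-hand side of \eqref{D} is therefore at most
$$\beta T^2\re\int r\rho+\Bigl(\frac{\beta c}{480}-\frac{\beta c}{120}+C_1\Bigr)T^5
\le\Bigl(1-\frac{c^2}{40}\Bigr)\beta T^2\re\int r\rho .$$
Solving \eqref{D} by variation of constants, we get the strictly better bound $|D|\le(1-c^2/40)\beta T^2$ for the same intensities.

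Finally, $\sup|D|/T^2$ over all intervals of length at most $T_0$ vanishes at $\lambda=0$. It is continuous in $\lambda$, because $\partial_\lambda D=O(T^3)$ for bounded $\lambda$ by \eqref{D} and Lemma~\ref{BOUND}. By the improvement just obtained, it never reaches $\beta$.
\end{proof}

It remains to pass from $\NN_n$ to $N_n$. Put $\varepsilon:=n^{-2/5}$ and consider the layer $U:=K\setminus(1-\varepsilon)K$, whose area $|U|$ is of order $\varepsilon$. In either model, let $B$ be the event that the convex hull of the points in $U$ contains $(1-\varepsilon)K$, and that the number $j$ of these points satisfies $|j-n|U||\le n^{0.48}$. This event depends only on the points in $U$. On $B$, so does the number of vertices.

If the first condition fails, then for some unit vector $\xi$ the cap
$$\{y\in K:\ \langle y,\xi\rangle>(1-\varepsilon)\max\nolimits_K\langle\cdot,\xi\rangle\}\subset U$$
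is empty. This cap contains the analogous cap with $\varepsilon/2$ in place of $\varepsilon$ and with a direction taken from a fixed net of size $O(1/\varepsilon)$. The smaller caps have area at least $c\varepsilon^{3/2}$. So the first condition fails with probability $O(\varepsilon^{-1}e^{-cn^{2/5}})$. By the Chernoff bound, the second fails with probability $O(e^{-cn^{0.36}})$. Thus in both models, for large $n$,
$$\P\{B\text{ fails}\}\le\exp(-n^{0.35}).$$
This is negligible in \eqref{main2}. By Lemma~\ref{BOUND} and the Cauchy--Schwarz inequality, the failure of $B$ is also negligible in \eqref{main1}.

The law of the points in $U$ in the uniform model has, with respect to the Poisson model, the density
$$\frac{\P\{\mathrm{Poisson}(n-n|U|)=n-j\}}{\P\{\mathrm{Poisson}(n)=n\}} .$$
On $B$ we have $j-n|U|=o(\sqrt n)$, so by Stirling's formula this density tends to $1$ uniformly. Hence \eqref{main1} and \eqref{main2} follow from Proposition~\ref{POISSON}.

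\begin{thebibliography}{99}

\bibitem{BT} F. Besau and C. Th\"ale, {\it Random convex chains through the lens of analytic combinatorics}, preprint.

\bibitem{Buc} C. Buchta, {\it The exact distribution of the number of vertices of a random convex chain}, Mathematika {\bf 53} (2006), 247--254.

\bibitem{CS} P. Calka and T. Schreiber, {\it Large deviation probabilities for the number of vertices of random polytopes in the ball}, Adv. Appl. Probab. {\bf 38} (2006), 47--58.

\bibitem{CY} P. Calka and J.E. Yukich, {\it Variance asymptotics for random polytopes in smooth convex bodies}, Probab. Theory Related Fields {\bf 158} (2014), 435--463.

\bibitem{FMN} V. F\'eray, P.-L. M\'eliot, and A. Nikeghbali, {\it Mod-$\phi$ Convergence: Normality Zones and Precise Deviations}, Springer, 2016.

\bibitem{FH} S. Finch and I. Hueter, {\it Random convex hulls: a variance revisited}, Adv. Appl. Probab. {\bf 36} (2004), 981--986.

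\bibitem{FA} A.S. Fokas and M.J. Ablowitz, {\it On a unified approach to transformations and elementary solutions of Painlev\'e equations}, J. Math. Phys. {\bf 23} (1982), 2033--2042.

\bibitem{Gro} P. Groeneboom, {\it Limit theorems for convex hulls}, Probab. Theory Related Fields {\bf 79} (1988), 327--368.

\bibitem{GLS} V.I. Gromak, I. Laine, and S. Shimomura, {\it Painlev\'e Differential Equations in the Complex Plane}, de Gruyter, 2002.

\bibitem{GrT} J. Grote and C. Th\"ale, {\it Concentration and moderate deviations for Poisson polytopes and polyhedra}, Bernoulli {\bf 24} (2018), 2811--2841.

\bibitem{GuT} A. Gusakova and C. Th\"ale, {\it On random convex chains, orthogonal polynomials, PF sequences and probabilistic limit theorems}, Mathematika {\bf 69} (2023), 413--446.

\bibitem{LSY} R. Lachi\`eze-Rey, M. Schulte, and J.E. Yukich, {\it Normal approximation for stabilizing functionals}, Ann. Appl. Probab. {\bf 29} (2019), 931--993.

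\bibitem{Mar} J.-F. Marckert, {\it The probability that $n$ random points in a disk are in convex position}, Braz. J. Probab. Stat. {\bf 31} (2017), 320--337.

\bibitem{MM} J.-F. Marckert and L. Morin, {\it Conditioning random points by the number of vertices of their convex hull: the bi-pointed case}, arXiv:2510.26330.

\bibitem{Par} J. Pardon, {\it Central limit theorems for uniform model random polygons}, J. Theoret. Probab. {\bf 25} (2012), 823--833.

\bibitem{Rei} M. Reitzner, {\it Central limit theorems for random polytopes}, Probab. Theory Related Fields {\bf 133} (2005), 483--507.

\bibitem{RS} A. R\'enyi and R. Sulanke, {\it \"Uber die konvexe H\"ulle von $n$ zuf\"allig gew\"ahlten Punkten}, Z. Wahrsch. Verw. Gebiete {\bf 2} (1963), 75--84.

\bibitem{Val} P. Valtr, {\it Probability that $n$ random points are in convex position}, Discrete Comput. Geom. {\bf 13} (1995), 637--643.

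\bibitem{Vu} V.H. Vu, {\it Sharp concentration of random polytopes}, Geom. Funct. Anal. {\bf 15} (2005), 1284--1318.

\bibitem{Vys} V.V. Vysotsky, {\it The area of exponential random walk and partial sums of uniform order statistics}, arXiv preprint, 2006.

\end{thebibliography}

\end{document}
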